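\documentclass[reqno,oneside,11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{minoration}[theorem]{Lower bound}
\theoremstyle{definition}
\newtheorem{mainquestion}{Question}
\renewcommand{\themainquestion}{\Alph{mainquestion}}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Comp}{\mathcal{C}}
\newcommand{\Full}{\widehat{\mathcal{C}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
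\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tame}{Tame}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\ord}{ord}
\newcommand{\TSL}{\Tame(\SL_2)}
\newcommand{\FSL}{\Fib(\SL_2)}
\newcommand{\ASL}{\Aut(\SL_2)}

\title[Wild automorphisms of an affine quadric threefold]{Wild automorphisms of an affine quadric threefold and the geometry of a square complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bisi, Furter and Lamy attached a square complex to the tame automorphisms of the affine quadric $\SL_2(\C)$. We extend it to all automorphisms, over an arbitrary field, and prove that each connected component is CAT(0) and hyperbolic. The stabilizer of a component lies strictly between the tame group and the full automorphism group, and we prove the Tits alternative for it. Finite tame groups of order prime to the characteristic are linearizable, but we construct dihedral groups of automorphisms of $\SL_2(\C)$ which are not. The same construction gives a non-linearizable action of the symmetric group $S_3$ on $\C^3$.
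\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
{\footnotesize\tableofcontents}

\section*{Introduction}

The automorphism group of the affine plane acts on a tree, over any field, and most of its properties can be read from this action. In dimension three, comparable actions are known for groups of \emph{tame} automorphisms in characteristic zero. The aim of this paper is to remove these two restrictions in the case of a quadric.

Let $k$ be a field and let $\SL_2\subset\A^4_k$ be the variety $x_1x_4-x_2x_3=1$. We denote by $\ASL$ its group of $k$-automorphisms, and by $\OO_4$ the orthogonal group of $x_1x_4-x_2x_3$. The tame group $\TSL$ is generated by $\OO_4$ and the \textbf{elementary} automorphisms
\[
\mat{x_1}{x_2}{x_3+x_1P}{x_4+x_2P},\qquad P\in k[x_1,x_2].
\]
For $k=\C$, Lamy and V\'en\'ereau \cite{LV} showed that it is a proper subgroup of $\ASL$. Bisi, Furter and Lamy \cite{BFL} made it act on a square complex $\Comp$ and proved that $\Comp$ is CAT(0) and hyperbolic. They deduced the linearizability of finite tame groups and the Tits alternative. Martin \cite{Ma} then used $\Comp$ to prove acylindrical hyperbolicity, and Dang \cite{Da} used it to study degree growth. For the tame group of $\A^3$ in characteristic zero, linearizability and the Tits alternative are due to Lamy and Przytycki \cite{LP1,LP2}.

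All these results depend on degree inequalities of Shestakov--Umirbaev type, which control the effect of an elementary automorphism. Kuroda \cite{Ku} recently obtained such an inequality in characteristic $p$, and deduced that the Nagata automorphism of $\A^3$ is wild when $p\ge7$. On the other hand, the definition of the complex makes sense for arbitrary automorphisms. It gives a square complex $\Full\supset\Comp$ on which $\ASL$ acts, and leads to the following questions.

\begin{mainquestion}
Is $\Full$ connected? Are its components CAT(0) and hyperbolic?
\end{mainquestion}

\begin{mainquestion}
Is every finite subgroup of $\Aut(\SL_2(\C))$ conjugate to a subgroup of $\OO_4$?
\end{mainquestion}

\begin{mainquestion}\label{que:tits}
Does the Tits alternative extend beyond the tame group?
\end{mainquestion}

We answer the first two questions, and give a partial answer to the third. Let $\Stab([x_1])$ be the group of \emph{all} automorphisms that multiply $x_1$ by a constant. We call \textbf{fibred group} the group
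\[
\FSL=\langle \OO_4,\ \Stab([x_1])\rangle .
\]

\begin{maintheorem}\label{thm:A}
Let $k$ be any field.
\begin{enumerate}
\item Each connected component of $\Full$ is CAT(0) and hyperbolic, and $\Comp$ is a convex subcomplex of one of them.
\item The stabilizer of this component is $\FSL$. It is the amalgamated product of $\TSL$ and $\Stab([x_1])$ over their intersection.
\item We have $\TSL\subsetneq\FSL\subsetneq\ASL$. In particular $\Full$ is not connected.
\end{enumerate}
\end{maintheorem}

The proof uses no Shestakov--Umirbaev inequality. It starts from the remark that, modulo one entry of an automorphism, the two adjacent entries are units which are determined up to order and scalars. This gives a Euclidean algorithm on the complex, and the main work is to show that the algorithm is confluent. Assertion (3) settles for the quadric the connectedness problem raised for affine space in \cite[\S6.2.1]{BFL}.

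The linearization theorem of \cite{BFL} extends to all fields, but not to all automorphisms.

\begin{maintheorem}\label{thm:B}
\begin{enumerate}
\item Over any field $k$, a finite subgroup of $\TSL$ whose order is invertible in $k$ is conjugate in $\TSL$ to a subgroup of $\OO_4$.
\item Let $n\ge3$, and let $k$ be algebraically closed with $2n\ne0$ in $k$. Then $\FSL$ contains a dihedral group of order $2n$ which is not conjugate in $\ASL$ to a subgroup of $\OO_4$.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{thm:C}
Over any field $k$, a finitely generated subgroup of $\FSL$ is virtually solvable or contains a free group of rank $2$.

Assume that $k$ has characteristic zero, or that only finitely many of its elements are algebraic over the prime field. Then there is an integer $N$ such that every subgroup of $\FSL$ contains either a free group of rank $2$, or a solvable subgroup whose index and derived length are at most $N$.
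\end{maintheorem}

The assumption in the second part is necessary, since $\SL_2(k_0)\subset\OO_4$ is a counterexample when $k_0\subset k$ is an infinite algebraic extension of a finite field. We do not obtain the Tits alternative for the whole of $\ASL$.

Finally, the construction behind Theorem \ref{thm:B} applies to affine space. Non-linearizable actions of reductive groups exist on $\C^4$, by \cite{Sc} and, for finite groups, \cite{MMP,FM}. On $\C^3$, Kraft and Russell \cite{KR} proved that a faithful action of a reductive group is linearizable if the group is infinite or fixes a variable. They left open the case of finite groups, and conjectured that it suffices to preserve a variable up to scalars. To our knowledge no counterexample was known on $\C^3$.

\begin{maintheorem}\label{thm:D}
For $n$ and $k$ as in Theorem \ref{thm:B}(2), the dihedral group of order $2n$ has a non-linearizable action on $\A^3_k$, which preserves a variable up to sign. In particular $S_3$ has a non-linearizable algebraic action on $\C^3$.
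\end{maintheorem}

Section \ref{sec:prelim} contains the algebraic tools and Section \ref{sec:complex} defines $\Full$. Links, simple connectedness and hyperbolicity are treated in Section \ref{sec:geometry}, and the resulting actions on trees in Section \ref{sec:amalgam}. Theorems \ref{thm:B}, \ref{thm:C} and \ref{thm:D} are proved in Section \ref{sec:applications}; the counterexamples in \S\ref{sec:nonlinear} use only \S\ref{sec:frames} and \S\ref{sec:flows}. Section \ref{sec:complements} gives the two examples that prove Theorem \ref{thm:A}(3). The technical statement behind confluence is proved in an annex.

\section{Preliminaries}\label{sec:prelim}

\subsection{Frames and degrees}\label{sec:frames}

Let $A=k[x_1,x_2,x_3,x_4]/(x_1x_4-x_2x_3-1)$. A \textbf{frame} is a matrix $F=\smat xyzt\in\SL_2(A)$ whose entries generate $A$. Frames are the same thing as automorphisms of $\SL_2$. For any frame we have
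\[
A[1/x]=k[x^{\pm1},y,z],\qquad A/xA=k[y^{\pm1},t],\qquad A/(x-c)A=k[y,z]\quad(c\in k^*),
\]
and $yz\equiv-1$ modulo $x$.

In every characteristic, $\OO_4$ is generated by the transposition and the maps $F\mapsto aFb$, where $a,b\in\GL_2(k)$ and $\det a\det b=1$. The entries of two frames span the same vector space if and only if the frames differ by an element of $\OO_4$. We call \textbf{row} a pair $(x,y)$ which is the first row of some frame. Using $\OO_4$, any basis of the plane spanned by a row or by a column of a frame is a row.

Given a frame, the \textbf{standard monomials} $x^ay^bz^it^j$ with $aj=0$ form a basis of $A$. Positive real weights with $\delta(x)+\delta(t)=\delta(y)+\delta(z)$ define a degree $\delta$ on $A$, namely the largest weight of a standard monomial that occurs. The associated graded ring is the domain $k[x,y,z,t]/(xt-yz)$, so $\delta(gh)=\delta(g)+\delta(h)$.

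\subsection{Flows}\label{sec:flows}

A \textbf{flow} on a $k$-domain $R$ is a morphism of $k$-algebras $\varphi\colon R\to R[T]$ such that $\varphi(a)\equiv a$ modulo $T$ for all $a$, and $\varphi(R)\not\subset R$. A nontrivial action of the additive group gives a flow; we shall not need the group law. The fixed elements form a proper subalgebra $R^\varphi$. By additivity of $\deg_T$, \emph{every divisor of a nonzero fixed element is fixed}. In particular $R^\varphi$ is algebraically closed in $R$.

The next lemma is Makar-Limanov's homogenization technique, see \cite{DHM}.

\begin{lemma}\label{lem:gr}
Let $-\delta$ be a real valuation on $R$, trivial on $k$. Assume that there are $a_1,\dots,a_r\in R$ such that each $a\in R$ is a linear combination of monomials in the $a_i$ of degree at most $\delta(a)$. For any flow $\varphi$ on $R$, there is a flow on $\gr R$ that fixes the leading terms of all elements of $R^\varphi$.
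\end{lemma}

\begin{proof}
Write $\varphi(a_i)=\sum_ja_{ij}T^j$. Extend $\delta$ to $R[T]$ by giving $T$ the weight
\[
\min\{(\delta(a_i)-\delta(a_{ij}))/j\,;\ j\ge1,\ a_{ij}\ne0\}.
\]
Then $\delta(\varphi(a_i))=\delta(a_i)$, so $\varphi$ does not increase degrees. It induces a morphism $\gr R\to(\gr R)[T]$ which is the identity modulo $T$ and fixes the required leading terms. This morphism moves the leading term of any $a_i$ that realizes the minimum.
\end{proof}

We recover a classical fact about the plane.

\begin{corollary}\label{cor:monic}
Let $K$ be a field and let $w\notin K[y]$ be a variable of $K[y,z]$. Then the leading coefficient of $w$ with respect to $z$ lies in $K^*$.
\end{corollary}

\begin{proof}
A variable is fixed by some flow. For $\delta(y)=1$ and $\delta(z)$ large, the leading term of $w$ is $cy^iz^e$ with $e=\deg_zw\ge1$. No flow fixes both $y$ and $z$, so $i=0$.
\end{proof}

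\subsection{Frames with a given row or entry}

Set $E(g)=\smat10g1$. To a frame $F=\smat xyzt$ with first row $r$ we attach the flow $\varphi_r$ defined by $\varphi_r(F)=E(T)F$. For $g\ne0$, let $\deg_rg$ and $\lead_rg$ be the degree and the leading coefficient of $\varphi_r(g)\in A[T]$. If $g=g_mz^m+\dots+g_0$ in $k(x,y)[z]$ with $g_m\ne0$, then $\deg_rg=m$ and $\lead_rg=x^mg_m$.

\begin{lemma}\label{lem:row}
\begin{enumerate}
\item If $\deg_rg=m$, then $g$ is a $k[x,y]$-linear combination of the $z^it^j$ with $i+j\le m$, and $\lead_rg$ lies in the ideal $(x,y)^m$ of $k[x,y]$. In particular the fixed algebra of $\varphi_r$ is $k[x,y]$.
\item The matrices in $\SL_2(A)$ with first row $r$ are the $E(g)F$ with $g\in A$. Such a matrix is a frame if and only if $g\in k[x,y]$. In particular $\varphi_r$ depends only on $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The image of a standard monomial $x^ay^bz^it^j$ has leading term $x^{a+i}y^{b+j}T^{i+j}$. This term determines the monomial, because $i=\min(a+i,i+j)$. Hence there is no cancellation among leading terms.

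(2) The first assertion is clear, and so is the sufficiency of $g\in k[x,y]$. Assume that $E(g)F=\smat xy{z'}{t'}$ is a frame. Then $z'$ generates $k[x^{\pm1},y,z]$ over $k[x^{\pm1},y]$, so it has degree $1$ in $z$, with leading coefficient $c\in k^*x^{\mathbb Z}$. As $z'=z+xg$, we get $\varphi_r(g)=g+(c-1)T$. The same argument for $t'$ gives $c\in k^*y^{\mathbb Z}$, so $c$ is constant. By (1) we have $c-1\in(x,y)$. Thus $c=1$ and $g\in k[x,y]$.
\end{proof}

Note that $k[x]=k[x,y]\cap k[x,z]$ is therefore algebraically closed in $A$. The following description of the automorphisms that fix an entry is essentially due to Blanc and van Santen \cite[\S4]{BvS}. We include a short proof.

\begin{lemma}\label{lem:entry}
Let $\smat xyzt$ be a frame and $B=k[x,y,z]$. A matrix $\smat x{y'}{z'}{t'}\in\SL_2(A)$ is a frame if and only if $k[x,y',z']=B$ and, for some $a\in k^*$, the pair $(y',z')$ is congruent modulo $xB$ to $(ay,a^{-1}z)$ or to $(az,a^{-1}y)$.
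\end{lemma}

\begin{proof}
These conditions give $t'-t\in B$, so they are sufficient. Conversely, assume that the matrix is a frame. Observe that $B\cap xA=(x,yz+1)B$. Let $j\ge0$ be minimal with $x^jy'\in B$. If $j>0$, the class of $x^jy'$ in $B/xB=k[y,z]$ is a nonzero multiple of $yz+1$. The flow of the row $(x,y')$ extends to $k[x^{\pm1},y,z]$. Lemma \ref{lem:gr} with $\delta=-\ord_x$ then gives a flow on this ring that fixes $yz+1$. It fixes $yz$, hence $y$ and $z$, and also the unit $x$, which is absurd.

So $y'\in B$. Similarly $z'\in B$, and by symmetry $B=k[x,y',z']$. Now $(x,yz+1)B=(x,y'z'+1)B$, so $y'z'=\lambda yz+\lambda-1$ in $k[y,z]$ for some $\lambda\in k^*$. This polynomial is reducible only for $\lambda=1$, and the congruence follows.
\end{proof}

Here is the main algebraic ingredient of Theorem \ref{thm:A}. It is proved in the Annex.

\begin{proposition}\label{pro:ladder}
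Consider an array of elements of $A$
\[
\begin{pmatrix}y_0&y_1&\cdots&y_\ell\\ t_0&t_1&\cdots&t_\ell\end{pmatrix},\qquad \ell\ge1,
\]
where the $y_i$ are pairwise non-proportional and $y_{i-1}t_i-y_it_{i-1}=1$ for $1\le i\le\ell$. Assume that $(y_0,t_0)$, $(y_\ell,t_\ell)$ and all the pairs $(y_{i-1},y_i)$ are rows. Then $\smat{y_0}{y_1}{t_0}{t_1}$ is a frame.
\end{proposition}

\section{Square complex}\label{sec:complex}

\subsection{Definitions}

We apply the construction of \cite[\S2]{BFL} to all frames. Square brackets denote the linear span over $k$. A frame $F=\smat xyzt$ defines a square whose vertices, in cyclic order, are
\[
[x],\quad[x,y],\quad[F]=[x,y,z,t],\quad[x,z].
\]
The complex $\Full$ is the union of these unit Euclidean squares, where two cells with the same vertices are identified. The \textbf{type} of a vertex is $1$, $2$ or $3$ according as its dimension is $1$, $2$ or $4$.

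The group $\ASL$ acts on $A$, hence on $\Full$, and it is transitive on squares. The stabilizer of $[x_1,x_2,x_3,x_4]$ is $\OO_4$. The squares of tame frames form a subcomplex $\Comp$, which for $k=\C$ is the complex of \cite{BFL}. We denote by $\Full_0$ the connected component of $[x_1]$.

\subsection{First properties}

\begin{lemma}\label{lem:squares}
\begin{enumerate}
\item The squares containing $[F]$ are indexed by $\p^1(k)\times\p^1(k)$. To a row vector $a$ and a column vector $b$ corresponds the square with vertices $[aFb]$, $[aF]$, $[F]$, $[Fb]$.
\item A square is determined by any two adjacent edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) follows from the description of $\OO_4$. It implies (2), unless the two edges meet at the vertex of type 1. In that case, after transposing and rescaling, we have frames $\smat xyzt$ and $\smat x{y'}{z'}{t'}$ with $y'=ay+bx$ and $z'=a'z+b'x$. Reducing modulo $x$ gives $aa'=1$. Then $t'=(y'z'+1)/x$ lies in $[x,y,z,t]$.
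\end{proof}

\begin{lemma}\label{lem:gallery}
Any two squares of $\Comp$ are joined by a sequence of squares of $\Comp$ in which consecutive terms share an edge. A square of $\Full$ that contains a vertex of $\Comp$ of type $2$ or $3$ lies in $\Comp$. The stabilizers of $\Comp$ and $\Full_0$ are $\TSL$ and $\FSL$.
\end{lemma}

\begin{proof}
The squares of $F$ and $h\circ F$ share an edge if $h$ is elementary. If $h\in\OO_4$, they are joined by a sequence as above, by Lemma \ref{lem:squares}(1). If $h\in\Stab([x_1])$, they share a vertex. Conversely, assume that these two squares share a vertex. If it has type 1, then $h\in\Stab([x_1])$. Otherwise $h$ is tame, by Lemma \ref{lem:row}(2). All the assertions follow.
\end{proof}

\section{Geometry of the complex}\label{sec:geometry}

\subsection{Links of vertices}\label{sec:links}

By Lemma \ref{lem:squares}, links have no multiple edges. The link of a vertex of type 3 is the complete bipartite graph on two copies of $\p^1(k)$. The link of a vertex of type 2 is the complete bipartite graph on its neighbours of type 1 and of type 3.

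Let $\smat xyzt$ be a frame and let $\LL(x)$ be the link of $[x]$. By Lemma \ref{lem:entry}, the image in $A/xA$ of a neighbour $[x,w]$ is one of the two lines $ky$ and $ky^{-1}$. We call this line the \textbf{side} of the neighbour. Adjacent vertices of $\LL(x)$ have opposite sides. Thus every link has a distinguished bipartition, and has no cycle of length less than $4$.

Two neighbours $[x,y]$ and $[x,w]$ are \textbf{twins} if $k[x,y]=k[x,w]$. By Lemma \ref{lem:entry}, this means that $w\in k^*y+xk[x]$. By Lemma \ref{lem:row}, the vertices adjacent to $[x,y]$ in $\LL(x)$ are the $[x,z+xP]$ with $P\in k[x,y]$. So twins are adjacent to the same vertices. Let $\overline\LL(x)$ be the simple graph obtained from $\LL(x)$ by identifying twins.

For $w\in k[x,y,z]$, let $d(w)$ be the lexicographic maximum of the pairs $(i+j,a)$ over the monomials $x^ay^iz^j$ of $w$. The rule $[x,w]\mapsto d(w)$ defines a function on the vertices of $\overline\LL(x)$.

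\begin{lemma}\label{lem:forest}
The graph $\overline\LL(x)$ is a forest. In the component of the edge from $[x,y]$ to $[x,z]$, no other edge has the same value of $d$ at both ends.
\end{lemma}

\begin{proof}
A path without backtracking that starts with this edge is represented by vertices $[x,w_i]$, where $\{w_0,w_1\}=\{y,z\}$ and
\[
w_{i+1}=w_{i-1}+xP_i,\qquad P_i\in k[x,w_i]\smallsetminus k[x].
\]
The function $d$ is additive and takes distinct values on the monomials $x^aw_i^b$, so $d(xP_i)>d(w_i)$. By induction $d(w_0)=d(w_1)<d(w_2)<\cdots$. Since the frame was arbitrary, both assertions follow.
\end{proof}

\subsection{Simple connectedness}\label{sec:sc}

We use the degree $\delta$ given by
\[
\delta(x_1)=4+\sqrt2+\sqrt3,\quad\delta(x_2)=4+\sqrt3,\quad\delta(x_3)=4+\sqrt2,\quad\delta(x_4)=4 .
\]
Its set of values is well ordered, and non-constant elements have degree at least $4$. Distinct standard monomials have distinct degrees. So if $\delta(g)=\delta(h)$, then $\delta(g-ch)<\delta(g)$ for some $c\in k^*$.

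A \textbf{minimum} of a vertex $v$ is a vertex of type 1 of least degree among those that share a square with $v$. A vertex of type 1 is its own minimum, and a vertex of type 2 has a unique minimum by the previous remark.

For a vertex of type 3, choose a frame $F=\smat xyzt$ of it with least sum of degrees. We have $\delta(x)+\delta(t)=\delta(y)+\delta(z)$. Adjacent entries have distinct degrees, since otherwise a row or column operation would lower the degrees of two entries. So we may assume $\delta(t)<\delta(y),\delta(z)<\delta(x)$. For $a=(a_1,a_2)$ and $b=(b_1,b_2)^t$ we obtain
\begin{equation}\label{eq:degrees}
\delta(aFb)=\delta(t)+\varepsilon(a)+\varepsilon'(b),
\end{equation}
where $\varepsilon(a)\ge0$ vanishes exactly when $a_1=0$, and $\varepsilon'(b)\ge0$ vanishes exactly when $b_1=0$. Hence $[t]$ is the unique minimum of $[F]$.

We direct an edge $v\subset v'$ from $v'$ to $v$ if the two vertices have the same minimum, and from $v$ to $v'$ otherwise. The \textbf{height} of a vertex is the pair formed by the degree of its minimum and by its type, with the lexicographic order. It decreases strictly along directed edges.

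By \eqref{eq:degrees}, each of the edges $[aFb]\subset[aF]$ and $[Fb]\subset[F]$ points to its smaller space exactly when $b_1=0$. Therefore \emph{opposite edges of a square have parallel directions}.

\begin{lemma}\label{lem:outgoing}
\begin{enumerate}
\item A vertex of type $1$ has at most one outgoing edge on each side.
\item Two distinct outgoing edges at a vertex of type $2$ or $3$ span a square.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An outgoing edge at $[x]$ ends at a vertex $[x,w]$ with $\delta(w)<\delta(x)$. Let $[x,w']$ be another such vertex on the same side. After rescaling, $w-w'$ is a multiple of $x$ of degree less than $\delta(x)$, so $w=w'$.

(2) At a vertex of type 3, the outgoing edges lead to the two neighbours that contain its minimum, and they span a square. Let $v$ be of type 2, with minimum $[y]$. Exactly one outgoing edge at $v$ leads to a vertex of type 1. Suppose that another leads to a vertex $V$ of type 3, and let $v'$ be the fourth vertex of the square through $[y],v,V$. Then the edge from $[y]$ to $v'$ is outgoing, and its side is opposite to that of $v$. So $v'$ is unique by (1), and $V$ is unique by Lemma \ref{lem:squares}(2).
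\end{proof}

\begin{proposition}\label{pro:sc}
The complex $\Full_0$ is simply connected, and each of its vertices is the origin of a directed path to $[x_4]$.
\end{proposition}

\begin{proof}
We follow the scheme of Newman's diamond lemma \cite{Ne}. Let $\Omega$ be the set of origins of directed paths to $[x_4]$. We prove by induction on the height of $v\in\Omega$ that:
\begin{enumerate}
\item[(a)] any two distinct outgoing edges at $v$ span a square;
\item[(b)] all outgoing edges at $v$ end in $\Omega$.
\end{enumerate}
There is no outgoing edge at $[x_4]$. If $v\ne[x_4]$, there is an edge $v\to v'$ with $v'\in\Omega$. Let $v\to v''$ be another outgoing edge. If the two edges span a square, then $v'$ and $v''$ both point to its fourth vertex, which lies in $\Omega$ by induction. Thus (a) implies (b).

By Lemma \ref{lem:outgoing}, it remains to prove (a) when
\[
v=[y_0],\quad v'=[y_0,y_1],\quad v''=[y_0,t_0],\qquad\delta(y_1),\delta(t_0)<\delta(y_0),
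\]
and $v',v''$ have opposite sides. Rescale $t_0$ so that $y_1t_0\equiv-1$ modulo $y_0$, and set $t_1=(y_1t_0+1)/y_0$. Note that $[y_1]\in\Omega$, by (b) applied to $v'$.

Suppose that we have built columns $0,\dots,i$ of an array as in Proposition \ref{pro:ladder}, with $\delta(y_0)>\dots>\delta(y_i)$ and $[y_i]\in\Omega$, but with no condition on the last column. The relations $y_{j-1}t_j=y_jt_{j-1}+1$ give
\[
\delta(t_i)-\delta(y_i)=\delta(t_0)-\delta(y_0)<0 .
\]
Moreover $t_i$ is not constant, since it is the inverse of $y_{i-1}$ modulo $y_i$. So $[y_i]\ne[x_4]$, and there is an outgoing edge from $[y_i]$ to some $[y_i,w]$ with $\delta(w)<\delta(y_i)$. After rescaling $w$ there are two cases, according to its side.
\begin{itemize}
\item If $w\equiv t_i$ modulo $y_i$, then $w=t_i$ for degree reasons. So $(y_i,t_i)$ is a row, and we stop.
\item If $w\equiv-y_{i-1}$ modulo $y_i$, set $y_{i+1}=w$ and $t_{i+1}=(wt_i+1)/y_i\in A$. Two applications of (b) give $[y_{i+1}]\in\Omega$, and we continue.
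\end{itemize}
The process stops because the degrees decrease. By Proposition \ref{pro:ladder}, $\smat{y_0}{y_1}{t_0}{t_1}$ is a frame, which proves (a).

By (b), an edge with one end in $\Omega$ has both ends in $\Omega$. So $\Omega$ is the vertex set of $\Full_0$. By (a) and induction on the height, any two directed paths from a vertex $v$ to $[x_4]$ are homotopic. Choose such a path $\gamma_v$ for each $v$. An edge $v\to v'$ is then homotopic to $\gamma_v\gamma_{v'}^{-1}$, so every loop is null-homotopic.
\end{proof}

A simply connected square complex whose links have no cycle of length less than $4$ is CAT(0) \cite[II.5.4 and II.5.6]{BH}. We obtain:

\begin{corollary}\label{cor:cat0}
The complex $\Full_0$ is CAT(0).
\end{corollary}

\subsection{Hyperbolicity}

An $n\times n$ \textbf{grid} is a subcomplex isomorphic to $[0,n]^2$ with its subdivision into unit squares. As in \cite[\S3.3]{BFL}, we bound the size of grids. Lemma \ref{lem:forest} replaces the Jacobian computation used there.

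\begin{proposition}\label{pro:grid}
There is no $9\times9$ grid in $\Full$.
\end{proposition}

\begin{proof}
Such a grid would contain an $8\times8$ grid with corners of type 1. The latter has nine interior vertices of type 1, which lie on three vertical and three horizontal lines. The four neighbours of one of these vertices form a cycle in its link. By Lemma \ref{lem:forest}, either the left and right neighbours are twins, or the upper and lower ones are. We show that the first case occurs at most once on each vertical line. By symmetry this gives $9\le3+3$, a contradiction.

Let $[x]$ be a vertex of type 1 on such a line, and let $[y]$, $[y']$ be the nearest vertices of type 1 to its left and to its right. The neighbours $[x,y]$ and $[x,y']$ are distinct and have the same side. After rescaling we have $y'=y+xP$, where $P\in A$ is non-constant and well defined up to a scalar.

Let $[z]$ be the next vertex of type 1 on the line, with $[t]$ to its left and $[t']$ to its right. By Lemma \ref{lem:squares}(1), we can choose generators such that $\smat xyzt$ and $\smat x{y'}z{t'}$ are frames. Then $y'=y+xP$ and $t'=t+zP$. So $P$ is the same, up to a scalar, all along the line.

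If $[x,y]$ and $[x,y']$ are twins, then $P\in k[x]$, so $k[x]$ is the algebraic closure of $k[P]$ in $A$. This algebra determines the vertex $[x]$, because $A/(x-c)A$ has non-constant units only for $c=0$.
\end{proof}

A CAT(0) square complex with grids of bounded size is hyperbolic \cite[Theorem 3.1]{Ge}. Since all components of $\Full$ are translates of $\Full_0$, we get:

\begin{corollary}\label{cor:hyp}
Each connected component of $\Full$ is CAT(0) and hyperbolic.
\end{corollary}

\section{Amalgamated product structures}\label{sec:amalgam}

\subsection{The tame group inside the fibred group}

\begin{proposition}\label{pro:convex}
The subcomplex $\Comp$ is convex in $\Full_0$. The link of $[x_1]$ in $\Comp$ is a single connected component of $\LL(x_1)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:gallery}, $\Comp$ is connected and each of its links is a union of components of the corresponding link in $\Full$. So $\Comp$ is locally convex, hence convex \cite[II.4.14]{BH}, hence simply connected. By the same lemma, $\Comp\smallsetminus\{[x_1]\}$ is connected. If the link of $[x_1]$ in $\Comp$ were disconnected, the Mayer--Vietoris sequence would give $H_1(\Comp)\ne0$.
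\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(1) and (2)]
By Lemma \ref{lem:gallery}, Corollary \ref{cor:hyp} and Proposition \ref{pro:convex}, only the amalgamated product remains. The complex $\Full_0$ is covered by translates of $\Comp$, and distinct translates meet only at vertices of type 1. Consider the incidence graph between these translates and the vertices of type 1. It is connected and its fundamental group is a quotient of $\pi_1(\Full_0)$, so it is a tree. The group $\FSL$ acts on this tree, with the edge from $\Comp$ to $[x_1]$ as a fundamental domain. We conclude by \cite[I.4.1, Theorem 6]{Se}.
\end{proof}

\subsection{A tree of hyperplanes}

The following construction is taken from \cite{BS} and \cite[\S4.2]{BFL}.

\begin{lemma}\label{lem:hyperplanes}
A subgroup of index at most $2$ of $\FSL$ acts on a tree, in such a way that each vertex stabilizer preserves a tree contained in the $1$-skeleton of $\Full_0$.
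\end{lemma}

\begin{proof}
At each vertex there are two ways to colour the edges in red and blue according to the distinguished bipartition of the link. A choice at one end of an edge determines a choice at the other end, and there is no monodromy around a square. By Proposition \ref{pro:sc} we get exactly two global colourings, and a subgroup of index at most 2 preserves each of them.

The hyperplanes dual to red edges are pairwise disjoint, and each of them separates $\Full_0$ into two parts. So the adjacency graph of the complementary regions is a tree. Each region contains exactly one component of the blue subgraph. Two blue edges never form a corner of a square, so this component is locally convex, and therefore it is a tree.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Linearizability}

As in \cite[\S5.1]{BFL}, we combine a fixed point theorem with averaging.

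\begin{proof}[Proof of Theorem \ref{thm:B}(1)]
The finite group $\Gamma$ fixes a point of the CAT(0) complex $\Comp$. Since it preserves types, it fixes a vertex. We must find a fixed vertex of type 3 in $\Comp$.

Assume that $\Gamma$ fixes $[x,y]$. By Lemma \ref{lem:row}, the frames with first row $r=(x,y)$ form an affine subspace of the space of $2\times2$ matrices over $A$, and they are all tame. For $\gamma\in\Gamma$ write $\gamma(r)=rb_\gamma$ with $b_\gamma\in\GL_2(k)$. Then
\[
F\mapsto\mat100{\det b_\gamma}\gamma(F)\,b_\gamma^{-1}
\]
is an affine action of $\Gamma$ on this subspace. The barycentre of an orbit is a frame whose span is $\Gamma$-stable.

Assume that $\Gamma$ fixes $[x]$. By Lemma \ref{lem:forest} and Proposition \ref{pro:convex}, the link of $[x]$ in $\Comp$ projects onto a tree in $\overline\LL(x)$. So $\Gamma$ preserves a vertex or an edge of this tree. For some tame frame $\smat xyzt$, it therefore preserves the space $W=ky+xk[x]$, or the pair formed by $W$ and $W'=kz+xk[x]$. In the first case, Maschke's theorem gives a stable complement $ky'$ to $xk[x]$ in $W$. Then $\Gamma$ fixes $[x,y']$, a case already treated. In the second case, take a stable complement $U$ to $xk[x]$ in $W+W'$. The lines $ky'=U\cap W$ and $kz'=U\cap W'$ are permuted by $\Gamma$. The vertices $[x,y']$ and $[x,z']$ are twins of $[x,y]$ and $[x,z]$, so together with $[x]$ they determine a square of $\Comp$. Its vertex of type 3 is fixed.
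\end{proof}

\subsection{Non-linearizable dihedral groups}\label{sec:nonlinear}

Here $k$ is algebraically closed, $n\ge3$ and $2n\ne0$ in $k$. Let $\omega$ be a primitive $n$-th root of unity. The automorphisms
\[
\rho\colon(x,y,z)\mapsto(x,\omega y,\omega^{-1}z),\qquad\sigma\colon(x,y,z)\mapsto(-x,z,y)
\]
of the field $k(x,y,z)$ generate a dihedral group $\Gamma$ of order $2n$. We perform affine modifications, in the sense of \cite{KZ}, along two curves in the planes $x=\pm1$ which are exchanged by $\sigma$. Set $d=n-1$ and
\[
u=\frac{y+z^d}{1-x},\qquad u'=\frac{z+y^d}{1+x},\qquad t=\frac{yz+1}x,
\]
\[
B'=k[x,y,z,u,u'],\qquad A'=B'[t].
\]
We have $\rho(u)=\omega u$, $\rho(u')=\omega^{-1}u'$ and $\rho(t)=t$, while $\sigma$ exchanges $u,u'$ and sends $t$ to $-t$. So $\Gamma$ acts on $B'$ and on $A'$.

\begin{lemma}\label{lem:model}
\begin{enumerate}
\item $B'=k[x,v,s]$ is a polynomial ring, with $\rho(v)=\omega v$ and $\rho(s)=\omega^{-1}s$.
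\item There is an isomorphism $A'\simeq A$ sending $x$ to $x_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Set $v=2u-z^d$. Since $y=(1-x)u-z^d$, we have $k[x,y,z,u]=k[x,z,v]$ and $y=v-(1+x)u$. Hence $s=(z+v^d)/(1+x)$ differs from $u'$ by an element of $k[x,z,v]$. As $z=(1+x)s-v^d$, we get $B'=k[x,z,v,s]=k[x,v,s]$.

(2) Set $Z=s-v^d$ and $Y=(v-Z^d)/2$, so that $B'=k[x,Y,Z]$. Modulo $xB'$ we have $Z\equiv z$ and $v\equiv2y+z^d$, hence $Y\equiv y$. So $(YZ+1)/x$ differs from $t$ by an element of $B'$, and $A'=k[x,Y,Z,(YZ+1)/x]$.
\end{proof}

Thus $\Gamma$ acts on $\A^3$, and it acts on $\SL_2$ as a subgroup of $\Stab([x_1])$. We first exclude linearizations in which $x$ is a coordinate.

\begin{lemma}\label{lem:relative}
There are no eigenvectors $X_2,X_3$ of $\rho$, with distinct eigenvalues, such that $\sigma(X_2)\in k^*X_3$ and $B'[1/x]=k[x^{\pm1},X_2,X_3]$.
\end{lemma}

\begin{proof}
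Assume the contrary and set $K=k(x)$. Then $K[X_2,X_3]=K[y,z]$. Because of $\sigma$, the polynomials $X_2$ and $X_3$ have the same degree $e$ in $y,z$. Their leading forms are not proportional over $K$, since they have distinct eigenvalues. Two non-proportional binary forms of the same degree are algebraically independent. So every element of $K[X_2,X_3]\smallsetminus K$ has degree at least $e$, which gives $e=1$. The eigenvalues $1,\omega,\omega^{-1}$ are distinct, hence $\{X_2,X_3\}=\{ay,bz\}$ with $a,b\in K^*$.

Now reduce modulo the prime element $1-x$ of $B'[1/x]$. The quotient is $k[v,s]=k[X_2,X_3]$. In this quotient $z=2s-v^d$ and $y=-z^d$ are nonzero, so $a$ and $b$ have neither a zero nor a pole at $x=1$. But then the classes of $X_2$ and $X_3$ both lie in $k[z]$, a contradiction.
\end{proof}

It remains to see that any linearization can be made to use $x$. We use the following remark.

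\medskip\noindent$(*)$ \emph{Let $X_2,X_3$ be eigenvectors of $\rho$ with distinct eigenvalues, whose lines are exchanged by $\sigma$. A non-constant form $P(X_2,X_3)$ that spans a $\Gamma$-stable line has two independent linear factors.}

\medskip\noindent Indeed $P$ would otherwise be a power of a linear form, whereas $[X_2,X_3]$ contains no stable line.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Assume that $B'$ is generated by a $\Gamma$-stable space $V$ of dimension $3$. By Lemma \ref{lem:model}(1), the fixed locus of $\rho$ is a line with coordinate $x$, and the eigenvalues of $\rho$ at each fixed point are $1,\omega,\omega^{-1}$. So $V$ has a basis $X_1,X_2,X_3$ of eigenvectors with these eigenvalues. The involution $\sigma$ preserves $kX_1$ and exchanges $kX_2$ and $kX_3$. The fixed line is $X_2=X_3=0$, and the restriction of $x$ to it has degree $1$ in $X_1$.

Give $X_2$ and $X_3$ the weight $1$, and $X_1$ a large weight. This grading is $\Gamma$-invariant. The leading term of $x$ is $X_1^iP(X_2,X_3)$, where $i=\deg_{X_1}x\ge1$ and $P$ is a form that spans a stable line. Since $x$ is a variable, it is fixed by a flow, and by Lemma \ref{lem:gr} so is its leading term. If $P$ were not constant, by $(*)$ the latter flow would fix $X_1$, $X_2$ and $X_3$. So $P$ is constant, and restricting to the fixed line gives $i=1$.

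Therefore $x\in k^*X_1+k[X_2,X_3]$, and $B'=k[x,X_2,X_3]$. This contradicts Lemma \ref{lem:relative}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
Assume that $A'$ has a frame $\smat{X_1}{X_2}{X_3}{X_4}$ with $\Gamma$-stable span. The fixed scheme of $\rho$ in $\Spec A'$ is defined by $v=s=0$. There $y=z=0$ and $xt=1$, so this scheme is the curve $D=\Spec k[x^{\pm1}]$.

In the coordinates $X_i$, the element $\rho\in\OO_4$ is semisimple. Its fixed space is nondegenerate and meets the quadric in a curve, so it is a plane. On the orthogonal plane $\rho$ has no nonzero fixed vector, so it is a rotation of order $n$. Changing the frame by $\OO_4$, we may assume that $\rho$ fixes $X_1,X_4$, and that $X_2,X_3$ are eigenvectors with distinct inverse eigenvalues. Then $\sigma$ preserves $[X_1,X_4]$ and exchanges $kX_2$ and $kX_3$.

The curve $D$ is given by $X_2=X_3=0$, and $X_1=X_4^{-1}$ is a coordinate on it. After exchanging $X_1,X_4$ if necessary and rescaling them, we have $X_1=x$ on $D$. Restriction to $D$ is injective on $[X_1,X_4]$, so $\sigma(X_1)=-X_1$ and $\sigma(X_4)=-X_4$. Moreover, in the expansion of $x$ in standard monomials, $X_1$ is the only term that involves neither $X_2$ nor $X_3$.

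Give $X_1,X_2,X_3,X_4$ the $\Gamma$-invariant weights $1,\sqrt2,\sqrt2,2\sqrt2-1$. By irrationality, the leading term of $x$ is $X_1^iP(X_2,X_3)$ or $X_4^iP(X_2,X_3)$, where $P$ is a form that spans a stable line. Since $x$ is an entry of a frame, it is fixed by a flow. By Lemma \ref{lem:gr}, its leading term is fixed by a flow on $k[X_1,\dots,X_4]/(X_1X_4-X_2X_3)$. If $P$ were not constant, by $(*)$ this flow would fix $X_2$ and $X_3$, hence $X_1X_4$, hence $X_1$ and $X_4$.

So $P$ is constant, and the leading term of $x$ is $X_1$. All other non-constant standard monomials have larger degree, so $x=X_1$. Then $B'[1/x]=A'[1/x]=k[x^{\pm1},X_2,X_3]$, which contradicts Lemma \ref{lem:relative}.
\end{proof}

\subsection{Tits alternative}

A group is \textbf{$N$-small} if it has a solvable subgroup whose index and derived length are at most $N$. A group satisfies the \textbf{bounded alternative} with constant $N$ if each of its subgroups is $N$-small or contains a free group $F_2$ of rank 2.

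A group is $N$-small as soon as its finitely generated subgroups are. Indeed each of these has a finite nonempty set of suitable subgroups, and the inverse limit of these sets is nonempty.

\begin{lemma}\label{lem:bounded}
The following groups satisfy the bounded alternative, with a constant that depends only on $N$ in the first two cases:
\begin{enumerate}
\item an extension of two groups that satisfy it with constant $N$;
\item a group acting on a tree, whose vertex stabilizers satisfy it with constant $N$;
\item $\PGL_2(K)$, if $K$ is a field as in the second part of Theorem \ref{thm:C}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be a subgroup that does not contain $F_2$.

(1) There is a normal subgroup $\Delta$ of $\Gamma$ such that $\Delta$ and $\Gamma/\Delta$ are $N$-small. The largest solvable normal subgroup $R$ of $\Delta$ has bounded index and bounded derived length, and it is normal in $\Gamma$. The centralizer of $\Delta/R$ in $\Gamma/R$ has bounded index, and it is a central extension of a subgroup of $\Gamma/\Delta$.

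(2) By \cite{PV}, a subgroup of index at most 2 of $\Gamma$ fixes a vertex or an end. In the second case, the signed translation length towards the end is a morphism to $\mathbb Z$, and each finitely generated subgroup of its kernel fixes a vertex. So this kernel is $N$-small, and we apply (1).

(3) We may assume that $\Gamma$ is finitely generated, hence virtually solvable by Tits' theorem \cite{Ti}. If $\Gamma$ has a nontrivial abelian normal subgroup, then it preserves a set of one or two points of $\p^1(\overline K)$, or lies in the normalizer $S_4$ of a Klein group. So it is solvable of derived length at most 3. Otherwise $\Gamma$ is finite. By the classification of Klein and Dickson \cite{Di}, it is trivial, isomorphic to $A_5$, or (in positive characteristic) conjugate over $\overline K$ to $\PSL_2(\mathbb F_q)$ or $\PGL_2(\mathbb F_q)$. In the last case the invariant $\mathrm{tr}^2/\det$ shows that $K$ contains all the squares of $\mathbb F_q$, which bounds $q$.
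\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
A finitely generated subgroup lies in the fibred group of a finitely generated subfield. So it is enough to prove the second part. Note that $K=k(x_1)$ satisfies the same assumption as $k$.

We first check the bounded alternative for vertex stabilizers. The groups $\OO_4$, $\GL_2(k)$ and the affine group of $K^2$ are built by extensions from abelian groups and subgroups of $\PGL_2(K)$, so Lemma \ref{lem:bounded} applies to them. This settles type 3. By Lemma \ref{lem:row}, the stabilizer of $[x_1,x_2]$ maps to $\GL_2(k)$ with abelian kernel, which settles type 2.

The group $\Stab([x_1])$ maps to $k^*$, and the kernel embeds in $\Aut(\A^2_K)$. By the theorem of Jung and van der Kulk \cite{vdK}, the latter group acts on a tree whose vertex stabilizers are conjugate to the affine group or to the solvable triangular group. Lemma \ref{lem:bounded} settles type 1.

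We conclude by Lemma \ref{lem:hyperplanes}, applying Lemma \ref{lem:bounded}(2) twice and then Lemma \ref{lem:bounded}(1).
\end{proof}

\section{Complements}\label{sec:complements}

\subsection{Examples}

The next two examples prove Theorem \ref{thm:A}(3). The field is arbitrary. We write $\smat xyzt$ for $\smat{x_1}{x_2}{x_3}{x_4}$ and set $s=y+z$. Consider the transformations
\[
\alpha_P=\mat x{y+xP}{z-xP}{t+(z-y)P-xP^2},\qquad
\beta_Q=\mat{x+(z-y)Q-tQ^2}{y+tQ}{z-tQ}t .
\]
They preserve the determinant and $s$. If $P$ depends only on $x,s$ and $Q$ only on $s$, their inverses are $\alpha_{-P}$ and $\beta_{-Q}$.

\begin{example}
The automorphism $\alpha_s\in\Stab([x_1])$ is not tame. Indeed the function $d$ of \S\ref{sec:links} takes the value $(1,1)$ on both $y+xs$ and $z-xs$. By Lemma \ref{lem:forest} and Proposition \ref{pro:convex}, the square of $\alpha_s$ does not lie in $\Comp$. Over $\C$ this is, up to a linear change of coordinates, the example of \cite[\S5]{LV}.
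\end{example}

\begin{example}
Let $\alpha=\alpha_{x/s}$, which is an automorphism of the open set $s\ne0$, and let $f_Q=\alpha^{-1}\circ\beta_Q\circ\alpha$. The entries of $f_Q$ are polynomials in $Q$ with coefficients in $A[1/s]$, and $f_0$ is the identity. So for $N$ large, $f_{s^N}$ and $f_{-s^N}$ are mutually inverse automorphisms of $\SL_2$. We show that $f_{s^N}=\smat{x'}{y'}{z'}{t'}$ does not belong to $\FSL$.

The last three entries of $\alpha$ are
\[
y_1=y+\frac{x^2}s,\qquad z_1=z-\frac{x^2}s,\qquad t_1=t+\frac{(z-y)x}s-\frac{x^3}{s^2},
\]
and we have
\[
x'=x+(z_1-y_1)s^N-t_1s^{2N},\qquad y'=y_1+t_1s^N-\frac{x'^2}s,\qquad z'=s-y'.
\]
Write $x'=x+sb$ with $b\in A$, and set
\[
y''=y'+bx'=y_1+t_1s^N-\frac{xx'}s,\qquad z''=s-y''.
\]
These elements of $A$ are congruent to $y'$ and $z'$ modulo $x'$. Extend the degree of \S\ref{sec:sc} to fractions. For $N$ large we have $\delta(x')=\delta(t_1)+2N\delta(s)$, and
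\[
\delta(y'')=\delta(z'')=\delta(x')+\delta(x)-\delta(s)=\delta(x')+\sqrt2 .
\]
An outgoing edge at $[x']$ would give an element of degree less than $\delta(x')$ of the form $y''-hx'$ or $z''-hx'$, with $h\in A$. This forces $\delta(h)=\sqrt2$, which is impossible. So $[x']$ has no outgoing edge. It is distinct from $[x_4]$, so by Proposition \ref{pro:sc} it does not lie in $\Full_0$.
\end{example}

\subsection{Further comments}

Since $\Full$ is disconnected, its geometry does not control the subgroups that preserve no component. The following case of Question \ref{que:tits} remains open.

\begin{question}
Does $\Aut(\SL_2(\C))$ satisfy the Tits alternative?
\end{question}

Kraft and Russell \cite[\S3]{KR} extend a linearization of a family of planes across the fibre over a \emph{fixed} point of the base. Our actions are linear outside the fibres $x=\pm1$, and they escape that argument because these two fibres are exchanged. The construction needs a non-abelian group of even order. It says nothing about abelian groups, nor about groups of odd order in characteristic 2.

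\section*{Annex}
\stepcounter{section}
\renewcommand{\thesection}{A}

We prove Proposition \ref{pro:ladder}. To each $2\times2$ block of the array we attach a degree and a leading coefficient, and we show that the degrees satisfy a convexity property.

\subsection{Half-frames}

A \textbf{half-frame} is a matrix $M=\smat xy{z'}{t'}\in\SL_2(A)$ such that $r=(x,y)$ is a row. Write $M=E(g)F$, where $F=\smat xyzt$ is a frame. Then
\[
\varphi_r(M)=E(\Theta)M,\qquad\Theta=T+\varphi_r(g)-g .
\]
Let $m=m(M)$ and $c=c(M)$ be the degree and the leading coefficient of $\Theta$. By Lemma \ref{lem:row} there are two cases:
\begin{itemize}
\item $m=\deg_rg\ge2$ and $c\in(x,y)^m\subset k[x,y]$;
\item $m=1\ge\deg_rg$ and $c\in1+(x,y)$, with $c=1$ exactly when $g\in k[x,y]$.
\end{itemize}
So $M$ is a frame if and only if $c$ is constant. We also have $\deg_rz'=m$ and $\lead_rz'=xc$, that is,
\begin{equation}\label{eq:lead}
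z'=x^{1-m}c\,z^m+(\text{terms of lower degree in }z)\quad\text{in }k(x)[y,z].
\end{equation}

\begin{lemma}\label{lem:half}
\begin{enumerate}
\item Let $U\in\SL_2(k[x,y])$ be such that the entries of $rU$ generate $k[x,y]$. Then $MU$ is a half-frame with the same $m$ and $c$ as $M$.
\item If $(x,z')$ is a row, then $c\in k[x]$. If $(y,t')$ is a row, then $c\in k[y]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The algebra generated by the entries of $FU$ contains the entries of $U$, hence those of $F$. So $FU$ is a frame. Since $\varphi_r$ fixes $U$, we get $\varphi_{rU}=\varphi_r$, and $\Theta$ is unchanged.

(2) If $(x,z')$ is a row, then $z'$ is a variable of $k(x)[y,z]$. Apply Corollary \ref{cor:monic} and \eqref{eq:lead}. The second assertion follows by using (1) with $U=\smat0{-1}10$.
\end{proof}

\subsection{Lower bound}

\begin{minoration}\label{mino}
Let $M=\smat xy{z'}*$ and $M'=\smat xw{z'}*$ be half-frames with the same first column, such that $k[x,y]\ne k[x,w]$. For every monomial $x^\beta y^\alpha$ of $c(M)$ we have
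\[
m(M')\ge m(M)+\alpha-\beta .
\]
\end{minoration}

\begin{proof}
We keep the above notation for $M$, and set $m'=m(M')$ and $K=k(x)$. Since $yz'\equiv wz'\equiv-1$ modulo $xA$, Lemma \ref{lem:entry} gives $w\in y+xk[x,y,z]$. Let $e=\deg_zw$. We have $e\ge1$, because $k[x,w]$ is algebraically closed in $A$ and differs from $k[x,y]$. If $w'$ is any element with $K[y,z]=K[w,w']$, then $m'$ is the degree of $z'$ in $w'$.

\medskip\noindent\underline{Case $e\ge2$.}
Let $\lambda$ be an indeterminate and $L=K(\lambda)$. By Corollary \ref{cor:monic}, the ring $L[y,z]/(w-\lambda)=L[w']$ is a free $L[y]$-module of rank $e$. The cokernel of multiplication by $z'$ has dimension $m'$ over $L$. This dimension is also the degree in $y$ of the determinant of the multiplication, which is the resultant $\mathrm{Res}_z(w-\lambda,z')$ up to a factor in $K^*$.

As a polynomial in $\lambda$, this resultant has leading coefficient $\pm(x^{1-m}c)^e$, by \eqref{eq:lead}. Hence
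\[
m'\ge e\deg_yc\ge2\alpha .
\]
If $\alpha+\beta\ge m$, this gives the result. Otherwise $m=1$ and $\alpha=\beta=0$, and the inequality to prove is $m'\ge1$.

\medskip\noindent\underline{Case $e=1$.}
Write $w=y+x(\pi z+Q)$ with $0\ne\pi\in k[x]$ and $Q\in k[x,y]$, using Corollary \ref{cor:monic}. Set $u=(w-y)/x$. Both $\pi z=u-Q$ and $x\pi t=y\pi z+\pi$ lie in $k[x,y,u]$. We have $z'/x=z/x+g$ with $\deg_rg\le m$ and $m\ge1$. So Lemma \ref{lem:row}(1) gives
\[
H:=(x\pi)^m\,z'/x\in k[x,y,u].
\]
As an element of $K[y,w]=K[y,z]$, the polynomial $H$ has degree $m'$ in $y$. By \eqref{eq:lead} it has degree $m$ in $w$, with leading coefficient $x^{-m}c$. Let $\gamma\in K^*$ be the coefficient of $y^\alpha w^m$ in $H$, so that $\ord_x\gamma\le\beta-m$.

Set $j=m+\alpha-m'$. If $j\le0$ there is nothing to prove, so assume $j>0$. Take the homogeneous part of $H$ of degree $m+\alpha$ in $y,w$, and put $y=1$. We get a polynomial $G\in K[w]$ of degree $m$, with leading coefficient $\gamma$. It is divisible by $w^j$, because $\deg_yH=m'$.

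The change of variables $w=y+xu$ is $K$-linear, so it respects homogeneous parts, and $G(1+xu)\in k[x,u]$. The polynomial $1+xu$ is primitive over $k[x]$. By Gauss's lemma,
\[
G(1+xu)/(1+xu)^j\in k[x,u].
\]
The leading coefficient in $u$ of this quotient is $\gamma x^{m-j}$. Hence $0\le(\beta-m)+(m-j)$, that is, $j\le\beta$, as required.
\end{proof}

\subsection{Proof of Proposition \ref{pro:ladder}}

Consider the half-frames $M_i=\smat{y_{i-1}}{y_i}{t_{i-1}}{t_i}$ and the algebras $S_i=k[y_{i-1},y_i]$. We have $M_{i+1}=M_i\smat0{-1}1h$ for some $h\in A$, with $hy_i=y_{i-1}+y_{i+1}$. If $S_i=S_{i+1}$, then $h\in S_i$, because $S_i$ is the fixed algebra of a flow. In that case $M_i$ and $M_{i+1}$ have the same $m$ and $c$ by Lemma \ref{lem:half}(1), and their first rows generate the same ideal of $S_i$.

Cut $\{1,\dots,\ell\}$ into maximal intervals $I_1,\dots,I_J$ on which $S_i$ is constant. Let $m_j,c_j$ be the values of $m,c$ on $I_j$. If $I_j=\{a+1,\dots,b\}$, its algebra is $k[y_a,y_{a+1}]=k[y_{b-1},y_b]$. We define two weighted degrees on it by
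\[
\mu_j^-(y_a)=-1,\quad\mu_j^-(y_{a+1})=1,\qquad\text{and}\qquad\mu_j^+(y_b)=-1,\quad\mu_j^+(y_{b-1})=1 .
\]
An irreducible polynomial not proportional to $y_b$ has a monomial not involving $y_b$. So its degree $\mu_j^+$ is at least $0$, and at least $1$ if the polynomial vanishes at the origin. In particular $\mu_j^+(y_a)\ge1$. The symmetric statements hold for $\mu_j^-$. Hence $\mu_j^++\mu_j^-$ is non-negative on every irreducible polynomial, including $y_a$ and $y_b$. By additivity,
\[
\mu_j^+(c_j)+\mu_j^-(c_j)\ge0 .
\]

For $j<J$, the half-frames $M_b\smat0{-1}10$ and $M_{b+1}$ have the same first column. Applying Lower bound \ref{mino} to them in both orders, we obtain
\[
\mu_j^+(c_j)\ \le\ m_{j+1}-m_j\ \le\ -\mu_{j+1}^-(c_{j+1})\ \le\ \mu_{j+1}^+(c_{j+1}).
\]
Thus $\mu_1^+(c_1)\le\mu_J^+(c_J)$. By Lemma \ref{lem:half}(2) we have $c_J\in k[y_\ell]$, so $\mu_J^+(c_J)\le0$. By the same lemma $c_1\in k[y_0]$, and we know that $\mu_1^+(y_0)\ge1$. It follows that $c_1$ is constant, so $M_1$ is a frame.\qed

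\end{document}
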